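\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\jx}{\langle x\rangle}

\begin{document}

\title[Generic mean convex flows]{Finiteness of singularities for generic mean convex flows in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the singularities of mean convex mean curvature flow with generic data. For almost every closed mean convex hypersurface in $\R^{n+1}$, we prove that the singularities at the first singular time are nondegenerate and finite in number. For almost every ambient metric, we prove that the entire flow, up to its extinction, has only finitely many singular points.
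\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega$ be a compact manifold with boundary, of dimension $n+1\geq 3$. We call a metric $g$ on $\Omega$ \emph{admissible} if $\partial\Omega$ has positive mean curvature and its level set flow becomes extinct in finite time. The flow is then described by its arrival time $u:\Omega\to[0,\infty)$. The hypersurface at time $t$ is $\{u=t\}$, and the singular points of the flow are the critical points of $u$. This paper is concerned with the number of singular points for typical data. We first recall what is known.

A convex hypersurface in $\R^{n+1}$ has a single singular point, by Huisken's theorem \cite{Hu}. For a general mean convex flow, every tangent flow is a round cylinder $\R^k\times S^m$ with $k+m=n$; see \cite{W1,W2,W3,HK,HH}. Colding and Minicozzi proved that the cylinder is unique, and that the singular set is rectifiable of dimension at most $n-1$ \cite{CM2,CM4}. The singular set need not be finite: a thin torus of revolution collapses onto a circle. Further examples are constructed in \cite{Ts}. It is a long-standing expectation that this behavior is exceptional, and that a generic flow has only finitely many singularities (cf. \cite{Il,SX,SWX1}). The genericity theory of \cite{CM1,CCMS} removes noncylindrical singularities, and does not address this question.

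The expected generic singularity is described by the normal form of Sun and Xue \cite{SX}. Suppose that a flow in $\R^{n+1}$ has a cylindrical singularity at the origin at time $0$. Write points as $(z,y)\in\R^k\times\R^{m+1}$, and write the rescaled flow $e^{\tau/2}M_{-e^{-\tau}}$ as a graph $|y|=\sqrt{2m}+\varphi$. After a rotation, there is a set $I\subset\{1,\dots,k\}$ such that
\begin{equation}\label{normal.form}
\tau\,\varphi\to\frac{\sqrt{2m}}{4}\sum_{j\in I}(z_j^2-2)\qquad\text{in $C^\infty_{\rm loc}$ as $\tau\to\infty$.}
\end{equation}

\begin{definition}
The singularity is \emph{nondegenerate} if $I=\{1,\dots,k\}$. In particular, spherical singularities are nondegenerate.
\end{definition}

Nondegenerate singularities are isolated, and the flow through them is described in \cite{SWX1}. For surfaces in $\R^3$, mean convex or not, Sz\'ekelyhidi \cite{Sz} showed that the singularities at the first singular time are generically nondegenerate. We are not aware of a corresponding result for $n\geq3$, where the cylinder can be degenerate in some of its directions and nondegenerate in others, or of one which covers all singular times.

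To state our results, let $\cS=[-1,1]^{\mathbb N}$, with the product of the normalized Lebesgue measures. A sequence $f_j$ of smooth functions or tensors is \emph{generating} if its linear span is dense in $C^\infty$ and $\sum_j\|f_j\|_{C^l}<\infty$ for every $l$.

\begin{theorem}\label{initial.data}
Let $M\subset\R^{n+1}$, $n\geq2$, be a closed embedded hypersurface with positive mean curvature. Let $f_j$ be a generating sequence of functions on $M$ with $\sum_j\|f_j\|_{C^2}$ sufficiently small, and let $M^s$ be the normal graph of $\sum_js_jf_j$. For almost every $s\in\cS$, the flow of $M^s$ has finitely many singular points at its first singular time. Each of them is nondegenerate and isolated in spacetime.
\end{theorem}

If the ambient metric is allowed to vary, we can treat all singular times at once.

\begin{theorem}\label{metrics}
Let $h_j$ be a generating sequence of symmetric $2$-tensors on $\Omega$ such that $g_s=g+\sum_js_jh_j$ is admissible for all $s\in\cS$. For almost every $s\in\cS$, the flow of $\partial\Omega$ in $(\Omega,g_s)$ has only finitely many singular points in spacetime.
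\end{theorem}

Admissibility holds for all metrics near a Euclidean one, and for all metrics with positive Ricci curvature and mean convex boundary. Hence we obtain:

\begin{corollary}
Let $\Omega$ be a compact domain with strictly mean convex boundary, either in $\R^{n+1}$ or in a manifold with positive Ricci curvature. After an arbitrarily $C^\infty$-small change of the metric, the flow of $\partial\Omega$ is smooth away from finitely many points in spacetime.
\end{corollary}

We do not prove that a perturbation of the initial hypersurface alone gives finiteness beyond the first singular time. The only step of our argument which does not extend to that situation is Proposition \ref{transversality}.

Our method comes from the proof of uniqueness of compact ancient Ricci flows by Brendle, Daskalopoulos, Naff, and Sesum \cite{BDNS}, which builds on \cite{ADS,BDS}. There, the difference of two solutions in the tip region is bounded by their difference in the cylindrical region. The latter is analyzed spectrally, after the symmetries of the equation have been used to remove the non-decaying modes. We apply this scheme to two flows with different data, moving toward a singular point rather than toward $t=-\infty$. The unstable modes are removed by translating the two singular points onto each other. In our setting the tip region has no symmetry and may contain further singularities, so we replace the weighted energy estimate of \cite{BDNS} by a maximum principle. The outcome is that the set of pairs (data, singular point) has a tangent space at every point, and a Sard-type lemma finishes the proof.

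Several other ideas are borrowed. Estimates which control the difference of two flows by its values on necks appear in \cite{SWX2,Sz,BL}. Our barrier is a nonlinear version of the supersolutions of the form $H-c$ used in \cite{BC}, and is implemented by doubling variables as in \cite{CIL}. The blow-up argument in Section \ref{cylindrical} follows Simon's three-annulus method \cite{Si}. The removal of degenerate necks by exciting the linear mode is the strategy of \cite{Sz}, and the use of backward uniqueness to produce Jacobi fields goes back to work of Sun and Xue. Finally, Bamler, Schulze, and Wang \cite{BSW} recently approximated the arrival time by Morse functions. In contrast, our perturbations are again exact solutions of the flow.

In Section \ref{prelim}, we collect facts about the arrival time. In Section \ref{overview}, we state four key propositions and deduce both theorems from them. Section \ref{tip} contains the estimate in the tip region. The four propositions are proved in Sections \ref{cylindrical}--\ref{neutral}.

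\section{Preliminary results on the arrival time}\label{prelim}

We write $g_E$ for the Euclidean metric. A \emph{cylinder} is a function
\[
u_C(z,y)=-\frac{|y|^2}{2m}
\]
associated with an orthogonal splitting $\R^{n+1}=\R^k\times\R^{m+1}$, $m\geq1$. Its \emph{axis} is $\{y=0\}$. A point is \emph{regular} for $u$ if it is not a critical point.

The following theorem summarizes the regularity theory of mean convex flows \cite{W1,W2,W3,HK,HH}, expressed in terms of the arrival time as in \cite{CM3}.

\begin{theorem}\label{structure}
Let $g$ be admissible, with arrival time $u$.
\begin{itemize}
\item[(i)] We have $u\in C^{1,1}(\Omega)$. At regular points, $u$ is smooth and satisfies
\[
\cF_g[u]:=-\operatorname{tr}_{(\nabla u)^\perp}\nabla^2u=1,\qquad|\nabla^2u|+|\nabla u|\,|\nabla^3u|\leq\Lambda,
\]
where the constant $\Lambda$ may depend on $g$.
\item[(ii)] Consider normal coordinates centered at a critical point. As $r\to0$, the functions $r^{-2}(u(rx)-u(0))$ subconverge locally uniformly, and every limit is a cylinder.
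\item[(iii)] If admissible metrics $g_i$ converge smoothly to $g$, and their arrival times converge uniformly to $u$, then the convergence is smooth near each regular point of $u$.
\end{itemize}
\end{theorem}

The bound in (i) restates the estimates $|\nabla^jA|\leq C_jH^{j+1}$, since $|\nabla u|=H^{-1}$. Statement (iii) is Brakke's regularity theorem combined with one-sided minimization.

In a chart, we have
\begin{equation}\label{chart}
\cF_g[u]=-a^{ij}(x,\nu)\,D_{ij}u+b(x,Du),\qquad\nu=-\frac{Du}{|Du|}.
\end{equation}
Here $a(x,\nu)\geq0$ has kernel $\R\nu$, and $b$ is homogeneous of degree one in $Du$. Let $\cL$ denote the linearization of $\cF_g$ at $u$. If we regard $t=u$ as time, then $\cL$ is a parabolic operator on the level sets, and $\cL v=0$ if and only if $Hv$ is a Jacobi field of the flow. On a cylinder, in the coordinates $z$, $\omega=y/|y|$, $t=u_C$, it is given by
\begin{equation}\label{linearized}
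\cL v=v_t-\Delta_zv-\frac{1}{2m|t|}\,\Delta_{S^m}v.
\end{equation}

\begin{lemma}\label{liouville}
Suppose that $v$ solves \eqref{linearized} with $\cL v=0$ on $\{y\neq0\}$, and that $|v|\leq C(1+|x|)^{3/2}$. Then $v$ is an affine function of $x=(z,y)$.
\end{lemma}

\begin{proof}
The coefficient of a spherical harmonic of degree $l$ in $v$ has the form $|t|^{\lambda_l}w(z,t)$, where $\lambda_l=\frac{l(l+m-1)}{2m}$ and $w_t=\Delta w$. Representing $w$ by the heat kernel from time $-R^2$, we obtain $|D_z^jw(z,t)|\leq CR^{3/2-2\lambda_l-j}$ for fixed $(z,t)$ and large $R$. Hence $w$ is affine in $z$ if $l=0$, constant if $l=1$, and zero if $l\geq2$. In each case $w_t=\Delta w=0$. Since $|t|^{1/2}\omega$ is a constant multiple of $y$, the assertion follows.
\end{proof}

\begin{lemma}\label{comparison}
Let $g,\tilde g$ be admissible metrics which are close in $C^1$, with arrival times $u,\tilde u$. Put $\sigma=|\tilde g-g|+|\nabla u|\,|\nabla\tilde g|$, and let $\Theta$ be smooth with $\Theta'>0$. At an interior local maximum of $\tilde u-\Theta(u)$ we have $\Theta'(u)\leq1+C\sigma$. At an interior local minimum we have $\Theta'(u)\geq1-C\sigma$. Here $C$ depends only on $n$ and on the constant $\Lambda$ of $u$.
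\end{lemma}

\begin{proof}
Consider a maximum. If the point is regular for $u$, it is regular for $\tilde u$, and
\[
1=\cF_{\tilde g}[\tilde u]\geq\cF_{\tilde g}[\Theta(u)]=\Theta'(u)\,\cF_{\tilde g}[u]\geq\Theta'(u)\,(1-C\sigma).
\]
Otherwise it is critical for both functions. Blowing up along a common sequence gives cylinders $-Q$ and $-\tilde Q$, with respect to $g$ and $\tilde g$, such that $\tilde Q\geq\Theta'(u)\,Q$. Then $\ker\tilde Q\subset\ker Q$, so $\tilde m\geq m$. For $X$ which is $g$-orthogonal to $\ker Q$, we have $Q(X)=|X|_g^2/(2m)$ and $\tilde Q(X)\leq|X|^2_{\tilde g}/(2m)$. This again gives $\Theta'(u)\leq1+C\sigma$. The case of a minimum is symmetric.
\end{proof}

Taking $\Theta$ linear, we obtain
\begin{equation}\label{lipschitz}
\sup_\Omega|\tilde u-u|\leq C\,\|\tilde g-g\|_{C^1},
\end{equation}
where $C$ depends on $g$. In the same way, if $\tilde g=g$ on $\{u\geq t\}$, then
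\begin{equation}\label{maximum}
\max_{\{u\geq t\}}|\tilde u-u|=\max_{\{u=t\}}|\tilde u-u|.
\end{equation}

A \emph{local solution} is a pair $(g,u)$ on the ball $B_4\subset\R^{n+1}$ which is obtained from an admissible metric and its arrival time by passing to a chart, rescaling, and adding a constant to $u$. We also count $(g_E,u_C)$ as a local solution.

\begin{definition}
A local solution is \emph{$(\Lambda,\varepsilon)$-cylindrical above the scale $r$} if the following holds:
\begin{itemize}
\item $\|g-g_E\|_{C^{10}}\leq\varepsilon$, and $|D^2u|+|Du|\,|D^3u|\leq\Lambda$ at regular points.
\item For each $R\in(r,4]$, there is a cylinder $u_C$ with $|u-u_C|\leq\varepsilon R^2$ on $B_R$.
\end{itemize}
If $r=0$, we simply say that it is $(\Lambda,\varepsilon)$-cylindrical.
\end{definition}

By Theorem \ref{structure}, for each critical point there is a $\Lambda$ such that, for any given $\varepsilon$, all sufficiently small rescalings in normal coordinates are $(\Lambda,\varepsilon)$-cylindrical. Note also that, if $g_i\to g_E$ in $C^{10}$ and $u_i\to u_C$ uniformly with $\Lambda$ fixed, then $Du_i\to Du_C$ by interpolation. Parabolic regularity then gives convergence in $C^5_{\rm loc}$ away from the axis.

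\begin{definition}
The \emph{size} of the difference of two local solutions is
\[
S=\|g_1-g_2\|_{C^{10}(B_4)}+\sup_{B_4}|u_1-u_2|.
\]
A \emph{variation} of $(g,u)$ of size at most $S$ is a function $v$ on the regular set of $u$ which arises as follows. There are local solutions $(g^\lambda,u^\lambda)$, with $g^\lambda$ smooth in $\lambda$, whose difference from $(g,u)$ has size at most $(S+o(1))|\lambda|$, and $(u^\lambda-u)/\lambda\to v$ locally uniformly on the regular set as $\lambda\to0$.
\end{definition}

A variation satisfies $\cL v=-\frac{d}{d\lambda}\big|_{\lambda=0}\cF_{g^\lambda}[u]$. The derivatives $D_eu$ are variations, and adding a constant $c$ to a variation increases its size by at most $|c|$.

\section{Overview of the proofs of Theorem \ref{initial.data} and Theorem \ref{metrics}}\label{overview}

In this section, we state the four main propositions and show that they imply both theorems. The first says that two solutions with a common singular point approach each other at a definite rate.

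\begin{proposition}\label{decay}
Given $\Lambda$, there exist $\varepsilon_1>0$ and $C$ with the following properties.
\begin{itemize}
\item[(i)] If two $(\Lambda,\varepsilon_1)$-cylindrical solutions have a difference of size $S$, then $|u_1-u_2|\leq CS\,|x|^{3/2}$ on $B_1$.
\item[(ii)] If $v$ is a variation of size at most $S$ of a $(\Lambda,\varepsilon_1)$-cylindrical solution, and $v=O(|x|^{3/2})$, then $|v|\leq CS\,|x|^{3/2}$ on $B_1$.
\end{itemize}
\end{proposition}

We will prove Proposition \ref{decay} in Section \ref{cylindrical}.

\begin{definition}
A critical point $x_0$ is \emph{flat} if $D_eu=O(|x-x_0|^{3/2})$ for some vector $e\neq0$.
\end{definition}

Since $|Du|\leq C|x-x_0|$, this notion does not depend on the chart.

\begin{proposition}\label{isolated}
A critical point which is not flat is an isolated critical point.
\end{proposition}

\begin{proposition}\label{nondegenerate}
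Suppose that the metric is Euclidean near a critical point which is not flat. Then the singularity is nondegenerate.
\end{proposition}

These two propositions are proved in Section \ref{nonflat} and Section \ref{neutral}.

We now put the two theorems in a common form. In the setting of Theorem \ref{initial.data}, let $\Omega$ be the region enclosed by $M$. We pull back $g_E$ by a diffeomorphism onto the region enclosed by $M^s$ which depends smoothly on $s$ and equals the identity outside a thin collar. We choose the collar so that each flow has left it by half its first singular time. Thus, in both settings we have a family of admissible metrics $g_s$ on $\Omega$, with arrival times $u^s$. We call a critical point \emph{relevant} if it occurs at the first singular time (for Theorem \ref{initial.data}), or at any time (for Theorem \ref{metrics}). We identify $\R^N$ with the first $N$ coordinate directions in $\cS$.

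\begin{lemma}\label{differentiability}
There is a Borel set $\cS_0\subset(-1,1)^{\mathbb N}$ of full measure with the following property. For $s\in\cS_0$ and every $N$, the map $w\mapsto u^{s+w}$, $w\in\R^N$, is differentiable at $w=0$, locally uniformly on the regular set of $u^s$.
\end{lemma}

\begin{proof}
By \eqref{lipschitz}, this map is pointwise Lipschitz. By Stepanov's theorem \cite[3.1.9]{Fe} and Fubini's theorem, for almost every $s$ it is differentiable at each point of a fixed countable dense subset of $\Omega$. By Theorem \ref{structure}(iii), near a regular point the difference quotients are bounded solutions of linear parabolic equations with uniformly controlled coefficients. Hence they are equicontinuous there, and the assertion follows.
\end{proof}

We denote the derivative by $V_w$. For $s\in\cS_0$ and a critical point $x_0$ of $u^s$, we define the vector space
\[
\cK_N(s,x_0)=\big\{(w,e)\in\R^N\times\R^{n+1}:V_w+D_eu^s-c=O(|x-x_0|^{3/2})\text{ for some }c\in\R\big\}.
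\]
The estimate is understood on the regular set.

\begin{proposition}\label{transversality}
If $s\in\cS_0$ and $x_0$ is a relevant critical point, then $\dim\cK_N(s,x_0)\leq N$ for all large $N$.
\end{proposition}

We will prove Proposition \ref{transversality} in Section \ref{unstable}.

\begin{proof}[Proof of Theorem \ref{initial.data} and Theorem \ref{metrics}]
The critical set is compact. By Propositions \ref{isolated} and \ref{nondegenerate}, it suffices to show that, for almost every $s$, no relevant critical point is flat. Fix $N$ and a chart from a countable atlas. Let $Z$ be the set of pairs $(s,x)$ such that $s\in\cS_0$, $x$ is a flat critical point of $u^s$ in the chart, and $\dim\cK_N(s,x)\leq N$. By Proposition \ref{transversality}, we only need to show that the projection of $Z$ to $\cS$ is a null set.

We first check measurability. The function $u^s(x)$ is continuous in $(s,x)$, so $Du^s$ and $V_w$ are Borel. Fix a countable dense set of test points. By compactness, $\dim\cK_N\geq d$ holds if and only if there is an integer $C$ with the following property: for each finite set of test points, there are $d$ orthonormal vectors $(w,e)$ and constants $|c|\leq C$ which satisfy the defining estimate, with constant $C$, at the regular points of that set. This is a Borel condition, and so is flatness, which means $\cK_0\neq0$. Thus the projection of $Z$ is analytic, hence measurable. By Fubini's theorem, we may fix $s_{N+1},s_{N+2},\dots$ and regard $Z$ as a subset of $\R^N\times\R^{n+1}$.

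For $\zeta=(s,x)$, let $E_\zeta$ be the normal chart of $g_s$ at $x$, defined by an orthonormal frame depending smoothly on $\zeta$. Given $R>0$, let $(g_\zeta,u_\zeta)$ be the local solution with
\[
u_\zeta(\xi)=R^{-2}\big(u^s(E_\zeta(R\xi))-u^s(x)\big).
\]
Let $Z_{\Lambda,R}$ be the set of $\zeta\in Z$ for which this solution is $(\Lambda,\varepsilon_1(\Lambda))$-cylindrical. The set $Z$ is a countable union of such sets.

Suppose that $\zeta_i\to\zeta$ in $Z_{\Lambda,R}$, and that $(\zeta_i-\zeta)/|\zeta_i-\zeta|\to(w,e)$. By \eqref{lipschitz}, the difference of the two local solutions has size at most $C|\zeta_i-\zeta|$. Proposition \ref{decay}(i) gives
\[
|u_{\zeta_i}-u_\zeta|\leq C\,|\zeta_i-\zeta|\,|\xi|^{3/2}.
\]
We divide by $|\zeta_i-\zeta|$ and pass to the limit at regular points. The quotients $(u^{s_i}(x_i)-u^s(x))/|\zeta_i-\zeta|$ are bounded, so we may assume that they converge to a number $c$. By Lemma \ref{differentiability}, we obtain
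\[
V_w+du^s(X)-c=O(|\xi|^{3/2}),
\]
where the smooth vector field $X$ is the derivative of $E_\zeta$ in the direction $(w,e)$. Since $X(x)=e$, we have $du^s(X)=D_eu^s+O(|\xi|^2)$. Therefore $(w,e)\in\cK_N(\zeta)$.

So every tangent direction of $Z_{\Lambda,R}$ at $\zeta$ lies in the space $\cK_N(\zeta)$, which has dimension at most $N$. Since $x$ is flat, this space contains a vector $(0,e)\neq0$. By Lemma \ref{sard}, the projection of $Z_{\Lambda,R}$ to $\R^N$ has measure zero.
\end{proof}

\section{Estimates in the tip region}\label{tip}

Given $r\geq0$, we write $\jx=(r^2+|x|^2)^{1/2}$. For a small constant $\delta$, the \emph{cylindrical region} of a local solution $u$ is
\[
\cC(u)=\{x\in\bar B_1:u(x)\leq-\delta^2\jx^2\}.
\]
Its complement in $\bar B_1$ is the \emph{tip region}. This is a thin neighborhood of the axis which contains all the singularities.

\begin{proposition}\label{barrier}
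Given $\Lambda$, there exists $\delta>0$ with the following property. Let $p\in[1,3]$, $r\in(0,1]$, and $\eta>0$. Let $(g_2,u_2)$ be $(\Lambda,\delta^2)$-cylindrical above the scale $r$. Let $(g_1,u_1)$ be a local solution such that, on $\bar B_1$,
\[
u_1\leq2\delta^2\jx^2,\qquad|g_1-g_2|+|D(g_1-g_2)|\leq\min\{\delta,\eta\,\jx^{p-2}\}.
\]
If $u_1-u_2\leq\eta\,\jx^p$ on $\cC(u_2)\cup\partial B_1$, then $u_1-u_2\leq2\eta\,\jx^p$ on $B_1$.
\end{proposition}

\begin{proof}
The constants $c,C,\beta$ below depend only on $n$ and $\Lambda$. We will choose $L$ large, and then $\delta$ small depending on $L$. Put
\[
\theta=2\eta\,\jx^p,\qquad\rho=\frac{L\theta}{\jx},\qquad\mathcal E=\{x\in\bar B_1:u_2\geq-\delta^2\jx^2,\ \theta\leq6\delta^2\jx^2\}.
\]

\emph{Step 1: A gradient bound.} Let $x\in\mathcal E$. Then $\rho(x)\leq\delta\jx$ if $6L\delta\leq1$. Comparing $u_2$ with a cylinder at the scale $2\jx$, we see that $x$ lies within distance $C\delta\jx$ of the axis. Hence $|u_2|\leq C\delta^2\jx^2$ on $B_{2\delta\jx}(x)$. Since $|D^2u_2|\leq\Lambda$, interpolation gives
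\begin{equation}\label{gradient}
|Du_2|\leq C\delta\jx\quad\text{on }\bar B_{\rho(x)}(x).
\end{equation}
In particular, $u_2(x)-u_2(x')\leq C\delta L\,\theta(x)\leq\theta(x)/4$ whenever $|x'-x|\leq\rho(x)$.

\emph{Step 2: Doubling the variables.} Suppose that $u_1-u_2>\theta$ somewhere in $B_1$. Such a point lies in the tip region, where $u_1-u_2\leq3\delta^2\jx^2$, so it belongs to $\mathcal E$. Hence the function
\[
G(x,x')=u_1(x)-u_2(x')-\theta(x),\qquad x\in\mathcal E,\quad|x'-x|\leq\rho(x),
\]
attains a positive maximum at some pair $(x_0,x_0')$. On $\partial\mathcal E$ we have $u_1-u_2\leq\theta/2$, and so $G<0$ by Step 1. Thus $x_0$ is an interior point of $\mathcal E$.

The point $x_0'$ minimizes $u_2$ on the closed ball of radius $\rho=\rho(x_0)$ around $x_0$. It is not a critical point, by Theorem \ref{structure}(ii), because a cylinder takes negative values in every half-space. Therefore $x_0'=x_0+\rho\nu$ and $Du_2(x_0')=-q\nu$, where $|\nu|=1$ and $q>0$.

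Let $T=-D^2u_2(x_0')|_{\nu^\perp}$, extended by $T\nu=0$, and let $\kappa=\rho/q$. We have $|T|\leq C$. By \eqref{chart} and \eqref{gradient}, the largest eigenvalue of $T$ is at least $c$. The level set through $x_0'$ has second fundamental form $T/q$ and is touched from inside by a ball of radius $\rho$. Thus $\kappa T\leq1$, and so $\kappa\leq C$. We fix $\beta\in(0,\frac12]$ such that $\beta\kappa|T|\leq\frac12$.

Put $E=(L^{-1}+\delta)\,\kappa$. By \eqref{gradient}, we have $q\leq C\delta\langle x_0\rangle$. Hence, at $x_0$,
\begin{equation}\label{errors}
q^{-1}|D\theta|+|D^2\theta|+\rho+|D\rho|+q\,|D^2\rho|+\eta\,\jx^{p-2}\leq CE.
\end{equation}

\emph{Step 3: A test function.} Choose a unit vector field $e$ near $x_0$ with $e(x_0)=\nu$ and $De(x_0)=\beta T/q$. Let $Y(x)=x+\rho(x)\,e(x)$ and $\psi=\theta+u_2\circ Y$. Then $\psi$ is smooth near $x_0$, and $u_1-\psi$ has a local maximum at $x_0$. At this point, for any vector $\xi$,
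\begin{align*}
DY(\xi)&=(1+\beta\kappa T)\,\xi+(D\rho\cdot\xi)\,\nu,\\
\nu\cdot D^2Y(\xi,\xi)&=D^2\rho(\xi,\xi)-\rho\,\beta^2q^{-2}\,|T\xi|^2,
\end{align*}
where we have used $|e|=1$. It follows that
\[
D\psi=-q\nu-q\,D\rho+D\theta,
\]
so $|D\psi+q\nu|\leq CqE$. Moreover,
\[
D^2\psi(\xi,\xi)=D^2\theta(\xi,\xi)+D^2u_2(DY(\xi),DY(\xi))-q\,D^2\rho(\xi,\xi)+\beta^2\kappa\,|T\xi|^2.
\]
In particular, $|D^2\psi|\leq C$. Using \eqref{errors}, we obtain on $\nu^\perp$
\begin{align*}
-D^2\psi&\geq(1+\beta\kappa T)^2\,T-\beta^2\kappa T^2-CE\\
&=T+\beta\kappa T^2\,(2-\beta+\beta\kappa T)-CE\\
&\geq T+\beta\kappa T^2-CE.
\end{align*}

\emph{Step 4: Conclusion.} Since $E\leq C(L^{-1}+\delta)$ is small, we have $Du_1(x_0)=D\psi(x_0)\neq0$. So $x_0$ is regular for $u_1$, and $1=\cF_{g_1}[u_1]\geq\cF_{g_1}[\psi]$ at $x_0$. In the expression \eqref{chart} for $\cF_{g_1}[\psi]$, we replace $g_1$ by $g_2$, $x_0$ by $x_0'$, and $D\psi$ by $-q\nu$ in the coefficients. By \eqref{errors}, the total error is at most $CE$. This gives
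\[
1\geq\cF_{g_2}[u_2](x_0')+c\,\beta\kappa\,|T|^2-CE\geq1+\big(c-C(L^{-1}+\delta)\big)\,\kappa.
\]
For $L$ large and $\delta$ small, this is a contradiction.
\end{proof}

From now on we fix this $\delta$. We choose $\varepsilon_0\ll\delta^2$ so that, for $r>0$, the cylindrical region of a solution which is $(\Lambda,\varepsilon_0)$-cylindrical above the scale $r$ consists of regular points. This is possible because $|Du-Du_C|\leq C\sqrt{\varepsilon_0}\,\jx$ by interpolation.

\begin{corollary}\label{tip.estimate}
Let $r\in[0,1]$. Let $W$ be either the difference of two solutions, or a variation of one solution, of size at most $S$. Assume that these solutions are $(\Lambda,\varepsilon_0)$-cylindrical above the scale $r$, and let $\cC$ be the union of their cylindrical regions. Then
\[
\sup_{B_1}\frac{|W|}{\jx^{3/2}}\leq2\,\sup_{\cC}\frac{|W|}{\jx^{3/2}}+4S.
\]
\end{corollary}

\begin{proof}
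Suppose first that $r>0$. For a difference, we apply Proposition \ref{barrier} twice, with $\eta=\max\{\sup_\cC|W|/\jx^{3/2},2S\}$. For a variation, we apply it to $u_1=u^\lambda$ and $u_2=u$, divide by $|\lambda|$, and let $\lambda\to0$ from either side. The difference quotients converge uniformly on $\cC$, which is a compact set of regular points. The case $r=0$ follows by letting $r\to0$.
\end{proof}

\section{Estimates in the cylindrical region and proof of Proposition \ref{decay}}\label{cylindrical}

\begin{lemma}\label{blowup}
For each $i$, let $W_i$ be either the difference of two $(\Lambda,\varepsilon_0)$-cylindrical solutions or a variation of one, of size at most $S_i>0$. Assume that the rescalings of these solutions by any sequence of scales tending to $0$ subconverge to cylinders with the Euclidean metric. Let $r_i\in[0,1]$, with $r_i=0$ in the case of a difference, and suppose that
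\[
N_i:=\sup_{B_1}\frac{|W_i|}{(r_i^2+|x|^2)^{3/4}}<\infty,\qquad\frac{N_i}{S_i}\to\infty.
\]
Then, along a subsequence, $r_i>0$ and $r_i\to0$. Moreover, the solutions rescaled by $r_i$ converge to a cylinder, and $W_i(r_ix)/(N_ir_i^{3/2})$ converges away from its axis to a nonzero affine function.
\end{lemma}

\begin{proof}
By Corollary \ref{tip.estimate}, there are points $x_i$ in the cylindrical region with $|W_i(x_i)|\geq\frac13N_i\ell_i^{3/2}$, where $\ell_i=(r_i^2+|x_i|^2)^{1/2}>0$. Since $|W_i|\leq S_i$, we have $\ell_i\to0$. Let
\[
v_i(x)=\frac{W_i(\ell_ix)}{N_i\,\ell_i^{3/2}},\qquad\text{so that}\qquad|v_i|\leq\big((r_i/\ell_i)^2+|x|^2\big)^{3/4}.
\]
After passing to a subsequence, the solutions rescaled by $\ell_i$ converge to cylinders.

In the case of a difference, the two limits coincide. Indeed, the difference of the rescaled solutions is $N_i\ell_i^{-1/2}v_i$. It is bounded at the point $x_i/\ell_i$, where $|v_i|\geq\frac13$, so $N_i\ell_i^{-1/2}$ is bounded. Hence the difference of the limits is a quadratic form bounded by $C|x|^{3/2}$, and it must vanish.

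Away from the axis, the level sets are graphs over the shrinking cylinder. The graph functions satisfy uniformly parabolic equations, and converge in $C^5_{\rm loc}$. Their difference, or variation, therefore satisfies a linear parabolic equation with convergent coefficients. After our normalization, the inhomogeneous term caused by the change of metric is $O(S_i\ell_i^{1/2}/N_i)$, which tends to $0$. By the interior Schauder estimates, a subsequence of $v_i$ converges in $C^2_{\rm loc}(\{y\neq0\})$ to a solution of $\cL v=0$.

The points $x_i/\ell_i$ stay in a compact subset of $\{y\neq0\}$, because they lie in the cylindrical region. Hence $v\neq0$. By Lemma \ref{liouville}, $v$ is affine. If $r_i/\ell_i\to0$, then $|v|\leq|x|^{3/2}$, which is impossible for a nonzero affine function. So $r_i/\ell_i$ has a positive limit along a subsequence, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
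In both cases $\sup_{B_1}|W|/|x|^{3/2}$ is finite, where $W=u_1-u_2$ or $W=v$. In case (i), this is because $|u_j|\leq C|x|^2$. If the proposition were false, we would find a sequence of $(\Lambda,\varepsilon_i)$-cylindrical counterexamples with $\varepsilon_i\to0$, $r_i=0$, and $N_i/S_i\to\infty$. This contradicts Lemma \ref{blowup}.
\end{proof}

\section{Analysis of the unstable modes and proof of Proposition \ref{transversality}}\label{unstable}

Fix $s\in\cS_0$ and a relevant critical point. We use normal coordinates centered at this point, write $g=g_s$, and put $u=u^s-u^s(0)$. Choose $r_i\to0$ such that $u_i(x)=r_i^{-2}u(r_ix)$ converges to a cylinder $u_C$.

\begin{lemma}\label{excite}
For large $i$, there are an integer $N_i$ and a linear map $l\mapsto w_i(l)\in\R^{N_i}$, defined on the linear functions $l$ on $\R^{n+1}$, such that $v_i(x)=V_{w_i(l)}(r_ix)$ has the following properties:
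\begin{itemize}
\item[(a)] It is a variation of $u_i$ on $B_4$ of size at most $C|l|$.
\item[(b)] On $B_4\cap\{y\neq0\}$, it converges to a function $v$ which extends smoothly across the axis, and $Dv(0)\neq0$ if $l\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
By linearity, it suffices to define $w_i$ on a basis. Let $\chi(z)\geq0$ be a radial bump function on $\R^k$ with $\chi(0)>0$. Write $l(x)=l'(z)+l''(y)$.

\emph{The setting of Theorem \ref{metrics}.} Let $\gamma(t)\geq0$ be a nontrivial bump function supported in $(-2,-1)$, and put $F=\gamma(u_C)\,\chi(z)\,l(x)$. This function has compact support away from the axis. For large $i$, the tensor
\[
h=f\,\frac{du\otimes du}{|du|_g^2},\qquad f(x)=r_i^{-2}F(x/r_i),
\]
is smooth and supported in $\{-3r_i^2\leq u\leq-\frac12r_i^2\}$. Replacing $g$ by $g+\lambda h$ does not change the induced metrics on the level sets of $u$, and it multiplies normal lengths by $(1+\lambda f)^{1/2}$. Since $\cF_g[u]=|\nabla u|\,H$, this gives $\cF_{g+\lambda h}[u]=(1+\lambda f)^{-1}$. So $h$ produces the inhomogeneous term $f$ in the linearized equation.

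We choose $w=w_i(l)$ so that $\|\sum_jw_jh_j-h\|_{C^{10}}\leq r_i^{10}|l|$. Let $B$ be a bounded, smooth, nondecreasing function with $B=0$ on $(-\infty,-4]$ and $B'\geq1$ on $[-3,-\frac12]$. We apply Lemma \ref{comparison} to $g_{s+\lambda w}$, with
\[
\Theta(t)=t\pm C|\lambda|\,|l|\,\big(B(t/r_i^2)+r_i^{10}\,t\big).
\]
The extrema are attained on $\partial\Omega$, and we obtain
\[
|u^{s+\lambda w}-u^s|\leq C|\lambda|\,|l|\,\big(B(u/r_i^2)+r_i^{10}\big).
\]
Replacing $\lambda$ by $\lambda r_i^2$ and rescaling gives (a). We also see that $v_i$ is bounded and tends to $0$ on $\{u_i\leq-4\}$. Hence $v_i$ converges away from the axis to the unique bounded solution of $\cL v=F$ which vanishes for $t\leq-4$.

\emph{The setting of Theorem \ref{initial.data}.} Let $t_i=-10r_i^2$. The flow is smooth until it reaches the hypersurface $\Sigma_i=\{u=t_i\}$, because our critical point occurs at the first singular time. Outside the collar, $HV_w$ is the Jacobi field whose initial value is $\sum_jw_jf_j$ times a fixed nowhere vanishing function.

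We claim that the restrictions of the functions $V_w$ to $\Sigma_i$ are dense in $C^0(\Sigma_i)$. Otherwise, a nonzero measure on $\Sigma_i$ annihilates all of them. The solution of the adjoint equation with this terminal value is smooth at earlier times. It vanishes at the initial time, since the $f_j$ have dense span. By backward uniqueness for parabolic equations on closed manifolds \cite{LM}, it vanishes identically, which is a contradiction.

Let $\Psi$ be a compactly supported smooth function which equals $\chi(z)\,l(x)$ near $\{u_C=-10\}$, with $|\Psi|\leq C|l|$. We choose $w=w_i(l)$ so that $|V_w-\Psi(\cdot/r_i)|\leq|l|/i$ on $\Sigma_i$. For large $i$, we have $B_{4r_i}\subset\{u>t_i\}$, and all the metrics are Euclidean on this set. Hence (a) follows from \eqref{maximum}. Moreover, $v_i$ converges away from the axis to the unique bounded solution of $\cL v=0$ on $\{-10\leq t<0\}$ with initial value $\chi(z)\,l(x)$.

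\emph{The limit.} In both settings, \eqref{linearized} shows that
\[
v=\phi_1(z,t)+l''(y)\,\phi_2(z,t),\qquad t=-\frac{|y|^2}{2m}.
\]
Here $\phi_1$ and $\phi_2$ solve the heat equation on $\R^k$, either with sources $\gamma\chi l'$ and $\gamma\chi$, or with initial values $\chi l'$ and $\chi$. They are smooth up to $t=0$. The heat kernel representation shows that $\phi_2(0,0)>0$, and that $D_z\phi_1(0,0)$ is a positive multiple of $Dl'$. This proves (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{transversality}]
Suppose that, for infinitely many $i$, there is a linear function $l_i$ with $|l_i|=1$ and a constant $c_i$ such that $V_{w_i(l_i)}-c_i=O(|x|^{3/2})$. By (a), the constants $c_i$ are bounded. Proposition \ref{decay}(ii) then gives
\[
|V_{w_i(l_i)}(r_ix)-c_i|\leq C|x|^{3/2}\quad\text{on }B_1,
\]
with $C$ independent of $i$. Passing to a subsequential limit, we obtain $|v-c|\leq C|x|^{3/2}$ for some $l\neq0$. This contradicts (b).

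Hence, for some $i$, the vectors $(w_i(l),0)$ form an $(n+1)$-dimensional space which meets $\cK_N$ trivially for all $N\geq N_i$. Since $\cK_N\subset\R^{N+n+1}$, we conclude that $\dim\cK_N\leq N$.
\end{proof}

\section{Analysis of nonflat singularities and proof of Proposition \ref{isolated}}\label{nonflat}

Suppose that the origin is a critical point which is not flat. We use normal coordinates and assume $u(0)=0$. After rescaling, we may assume that $(g,u)$ is $(\Lambda,\varepsilon_0/4)$-cylindrical, and that the same bounds hold on $B_8$. For a unit vector $e$, put
\[
N(e,r)=\sup_{B_1}\frac{|D_eu|}{(r^2+|x|^2)^{3/4}},\qquad v_{e,r}(x)=\frac{(D_eu)(rx)}{N(e,r)\,r^{3/2}}.
\]
Then
\begin{equation}\label{growth}
|v_{e,r}|\leq(1+|x|^2)^{3/4}\quad\text{on }B_{1/r}.
\end{equation}

\begin{lemma}\label{linear.mode}
Let $r_i\to0$, and let $e_i$ be unit vectors. Along a subsequence, $r_i^{-2}u(r_ix)$ converges to a cylinder, and $v_{e_i,r_i}$ converges away from its axis to a nonzero affine function $v$. If $x_i$ are critical points of $u$ with $x_i/r_i\to\hat x$, then $v(\hat x)=0$. In particular, $v$ is linear.
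\end{lemma}

\begin{proof}
Since the origin is not flat, $N(e,r)$ increases to infinity as $r\to0$. By Dini's theorem, this is uniform in $e$. So the first assertion follows from Lemma \ref{blowup}.

The point $\hat x$ lies on the axis. Fix $\mu\in(0,1)$. For large $i$, the solution $u(x_i+\cdot)$ is $(\Lambda,\varepsilon_0)$-cylindrical above the scale $\mu r_i$. Indeed, at scales much larger than $r_i$ the translation is negligible, and at the remaining scales we use the convergence to a cylinder. We apply Corollary \ref{tip.estimate}, with center $x_i$ and $r=\mu r_i$, to the variation
\[
W_i=D_{e_i}u-v(\hat x)\,N_i\,r_i^{3/2},\qquad N_i=N(e_i,r_i).
\]
The size of $W_i$ is bounded independently of $i$, and so it is negligible compared with $N_i$.

On the cylindrical region, the convergence to $v$ and the bound \eqref{growth} give, for large $i$,
\[
|W_i(x)|\leq C\mu^{-1/2}\,N_i\,(\mu^2r_i^2+|x-x_i|^2)^{3/4},
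\]
with $C$ independent of $\mu$. By Corollary \ref{tip.estimate}, the same bound holds, with a larger $C$, at all regular points of $B_1(x_i)$. Regular points are dense and $D_{e_i}u$ is continuous, so it also holds at $x_i$, where $D_{e_i}u=0$. This gives $|v(\hat x)|\leq C\mu$. Letting $\mu\to0$ proves the second assertion. The last one is the case $x_i=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{isolated}]
Suppose that there are critical points $x_i\to0$ with $r_i=|x_i|>0$. We may assume that $x_i/r_i\to\hat x$ and that $r_i^{-2}u(r_ix)\to u_C$. Fix a closed ball $K$ disjoint from the axis. By Lemma \ref{linear.mode}, the norms $\|v_{e,r_i}\|_{L^2(K)}$ are bounded from below, uniformly in $e$, for large $i$. Hence we can find a basis of $\R^{n+1}$, depending on $i$, for which the functions $(D_eu)(r_i\,\cdot)$ are orthonormal in $L^2(K)$. By Lemma \ref{linear.mode}, these functions subconverge to $n+1$ orthonormal linear functions, all of which vanish at $\hat x$. Since $|\hat x|=1$, this is impossible.
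\end{proof}

\section{Analysis of the neutral modes and proof of Proposition \ref{nondegenerate}}\label{neutral}

We keep the notation of Section \ref{nonflat}. The metric is now Euclidean, and we choose coordinates in which \eqref{normal.form} holds. Let $r=e^{-\tau/2}$ and $u_r(x)=r^{-2}u(rx)$. The rescaled flow is $\tilde M_\tau=\{u_r=-1\}$.

\begin{lemma}\label{graphical}
For large $\tau$, the set $\tilde M_\tau\cap B_{2\tau^{1/4}}$ is contained in the graph of a function $\varphi$ with
\[
|\varphi|+|\nabla\varphi|+|\nabla^2\varphi|\leq C\tau^{-1}(1+|z|)^3.
\]
\end{lemma}

\begin{proof}
By \eqref{normal.form}, we have $|u-u_C|\leq C|x|^2/(1+|\log|x||)$ on the set $\{x\in \bar B_1:\min(u,u_C)\leq-\delta^2|x|^2\}$. Hence
\[
|u-u_C|\leq\frac{C}{r\,|\log r|}\,(r^2+|x|^2)^{3/2}
\]
on the cylindrical regions of $u$ and $u_C$ at scale $r$, and also on $\partial B_1$. By Proposition \ref{barrier} with $p=3$, the same holds on all of $B_1$, with a larger $C$. In other words, $|u_r-u_C|\leq C\tau^{-1}(1+|x|^2)^{3/2}$. The right-hand side tends to $0$ uniformly for $|x|\leq3\tau^{1/4}$. So the flow is a small graph over the cylinder in that region, and the derivative bounds follow from the interior Schauder estimates.
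\end{proof}

Let $\Phi=H-\frac12\langle x,\nu\rangle$, so that $\tilde M_\tau$ moves with velocity $-\Phi\nu$. Let $d\mu=e^{-|x|^2/4}\,dA$ and $\Delta_*=\Delta-\frac12\,x^\top\cdot\nabla$. The operator $\Delta_*$ is symmetric with respect to $d\mu$, and we have the standard identities
\[
\partial_\tau\nu=\Delta_*\nu+|A|^2\nu,\qquad\Delta_*x=-\Phi\nu-\tfrac12x,\qquad\partial_\tau\,d\mu=-\Phi^2\,d\mu.
\]
Let $\chi_\tau(x)=\chi(\tau^{-1/4}|x|)$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. We define a linear map $P(\tau)$ of $\R^{n+1}$ by
\[
P(\tau)\,e=\int_{\tilde M_\tau}\chi_\tau\,\langle e,\nu\rangle\,x\,d\mu.
\]

\begin{lemma}\label{ode}
For large $\tau$, $P(\tau)$ is invertible, and $\tau\,P'P^{-1}\to-\Pi$, where $\Pi$ is the orthogonal projection onto the coordinates $z_j$ with $j\in I$.
\end{lemma}

\begin{proof}
On $\tilde M_\tau$ we have $\langle e,\nu\rangle=-H\,D_eu_r=-\mathfrak n\,H\,v_{e,r}$, where $\mathfrak n=N(e,r)\,r^{1/2}$. Consider any sequence $\tau_i\to\infty$ and unit vectors $e_i$. By Lemma \ref{linear.mode}, a subsequence of $\langle e_i,\nu\rangle/\mathfrak n_i$ converges locally to a linear function $l\neq0$ on $\Sigma=\R^k\times S^m(\sqrt{2m})$. By \eqref{growth} and Lemma \ref{graphical}, these functions are bounded by $C(1+|x|)^{3/2}$ on the support of $\chi_{\tau_i}$. Hence
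\[
\mathfrak n_i^{-1}\,P(\tau_i)\,e_i\to X:=\int_\Sigma l(x)\,x\,d\mu\neq0.
\]

Integrating by parts, we obtain
\[
P'(\tau)\,e=\int_{\tilde M_\tau}\chi_\tau\,\langle e,\nu\rangle\,\Big[\big(|A|^2-\tfrac12-\Phi^2\big)\,x-2\Phi\nu\Big]\,d\mu+O\big(\mathfrak n\,e^{-\sqrt\tau/5}\big),
\]
where the last term accounts for the derivatives of $\chi_\tau$. To first order in $\varphi$, we have $|A|^2=\frac12-\varphi/\sqrt{2m}$ if $\varphi$ depends only on $z$. The linearization of $\Phi$ vanishes on the functions $z_j^2-2$. Therefore, \eqref{normal.form} implies
\[
\tau\,\big(|A|^2-\tfrac12\big)\to-\frac14\sum_{j\in I}(z_j^2-2),\qquad\tau\,\Phi\to0
\]
locally uniformly. By Lemma \ref{graphical}, we may use dominated convergence. This gives
\[
\mathfrak n_i^{-1}\,\tau_i\,P'(\tau_i)\,e_i\to-\frac14\sum_{j\in I}\int_\Sigma(z_j^2-2)\,l(x)\,x\,d\mu=-\Pi X.
\]
In the last step we have used that $z_j^2$ and $z_j^4$ have averages $2$ and $12$ with respect to $d\mu$, that $z_j^2-2$ is orthogonal to the squares of the other coordinates, and that the off-diagonal terms vanish by parity.

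Since the sequences were arbitrary, $Pe\neq0$ for large $\tau$, and $|\tau P'e+\Pi Pe|=o(|Pe|)$ uniformly in $e$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nondegenerate}]
By Lemma \ref{ode},
\[
\frac{d}{d\tau}\log|\det P|=\frac{-|I|+o(1)}{\tau},
\]
and so $|\det P(\tau)|=\tau^{-|I|+o(1)}$. On the other hand, $P$ is bounded, and Lemma \ref{graphical} gives $|Pe|\leq C\tau^{-1}$ for unit vectors $e$ in the axis $\R^k$. Thus $|\det P(\tau)|\leq C\tau^{-k}$. We conclude that $|I|=k$.
\end{proof}

\appendix
\section{A Sard lemma}

A \emph{tangent direction} of a set $Z$ at $\zeta\in Z$ is a limit of $(\zeta_i-\zeta)/|\zeta_i-\zeta|$, where $\zeta_i\in Z\setminus\{\zeta\}$ and $\zeta_i\to\zeta$. The following lemma is a standard consequence of the area formula (cf. \cite[3.2.3, 3.3.5]{Fe}). No measurability is assumed.

\begin{lemma}\label{sard}
Let $Z\subset\R^N\times\R^d$, and let $\pi$ be the projection to $\R^N$. Suppose that, for each $\zeta\in Z$, the tangent directions at $\zeta$ lie in a subspace $\cK_\zeta$ which has dimension at most $N$ and meets $\ker\pi$ nontrivially. Then $\pi(Z)$ has measure zero.
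\end{lemma}

\begin{proof}
Fix a countable dense family of $N$-planes. For each $\zeta\in Z$, there is a plane in this family, with orthogonal projection $\operatorname{pr}$, and an integer $j$, such that $|\zeta'-\zeta|\leq2\,|\operatorname{pr}(\zeta'-\zeta)|$ for all $\zeta'\in Z\cap B_{1/j}(\zeta)$. Hence $Z$ is a countable union of sets $G(E)$, where $E\subset\R^N$ and $G$ is bi-Lipschitz on $E$. We extend $G$ to a Lipschitz map on $\R^N$.

At almost every point $a\in E$, the map $G$ is differentiable and $E$ has outer density one. At such a point, every unit vector in the image of $DG(a)$ is a tangent direction of $Z$. So this image is contained in $\cK_{G(a)}$. Since $\pi(\cK_{G(a)})\neq\R^N$, we have $\det D(\pi\circ G)(a)=0$. By the area formula, $\pi(G(E))$ has measure zero.
\end{proof}

\end{document}
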